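\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\rd}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\vr}{\varrho}
\newcommand{\vp}{\varphi}
\newcommand{\bv}{\mathbf v}
\newcommand{\ba}{\mathbf a}
\newcommand{\one}{\mathbf 1}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\ft}{\mathfrak t}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{On the threshold for global regularity of bi-rotational Euler flows without swirl}
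\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Euler flows in $\R^{n+1}\times\R^{m+1}$ with bi-rotational symmetry and no swirl, for which global wellposedness was known in dimensions $d=n+m+2\le 6$. We first prove that nonnegative, compactly supported data with bounded relative vorticity give global solutions whenever $n\le 3m+4$, in particular for all $d\le10$, and we bound the growth of the support. We then prove that for $m=1$ both the range and the growth rate are optimal. In every dimension $d\ge 11$ there is a smooth, compactly supported initial vorticity whose solution blows up in finite time. The solution is close to a Hill vortex that sheds fluid, accelerates and escapes to infinity.
\end{abstract}

\maketitle

\section{Introduction}

Let $n,m\ge1$ and $d=n+m+2$. We consider the incompressible Euler equations
\begin{equation}\label{eq:euler}
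\rd_t\bv+\bv\cdot\nb\bv+\nb P=0,\qquad \nb\cdot\bv=0
\end{equation}
in $\R^d=\R^{n+1}\times\R^{m+1}$. Let $r$ and $s$ be the lengths of the two components of $\mathbf x\in\R^d$. A solution is \emph{bi-rotational without swirl} if
\[
\bv=u^r(t,r,s)\,\mathbf e_r+u^s(t,r,s)\,\mathbf e_s .
\]
The nonzero entries of its vorticity tensor are $\pm x_ix_jw/(rs)$, $i\le n+1<j$, where $w=\rd_ru^s-\rd_su^r$ is the scalar vorticity. On the quadrant $\Pi=\{r,s\ge0\}$, equation \eqref{eq:euler} reduces to the transport of the relative vorticity:
\begin{equation}\label{eq:transport}
(\rd_t+u^r\rd_r+u^s\rd_s)\frac{w}{r^ns^m}=0 .
\end{equation}
We write $L(t)=\max\{|\mathbf x|:\mathbf x\in\supp w(t)\}$.

Egamberganov and Lim \cite[Theorem 1.2]{EL} proved global wellposedness for $d\le6$ when the relative vorticity is bounded and decays at infinity. They bound $\|w(t)\|_{L^\infty}$ by $t^4$, $t^{12}$ and $e^{Ct}$ for $d=4,5,6$, respectively. We ask whether a restriction on the dimension is necessary, and where the threshold lies.

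\subsection{Main results}

The first result enlarges the range of dimensions and lowers the growth rates when the vorticity has one sign.

\begin{thm}\label{thm:global}
Assume $\nu:=n/(3m+4)\le1$. Let $w_0\ge0$ be compactly supported, with $w_0/(r^ns^m)\in L^\infty$. Then the Yudovich-type solution with initial datum $w_0$ is global, and
\[
L(t)\le\begin{cases}C(1+t)^{1/(1-\nu)},&\text{if } n<3m+4,\\ Ce^{Ct},&\text{if } n=3m+4,\end{cases}
\qquad \|w(t)\|_{L^\infty}\le CL(t)^{d-2},
\]
where $C=C(n,m,w_0)$.
\end{thm}

The second result shows that Theorem \ref{thm:global} is sharp for $m=1$, and that global wellposedness fails in every dimension $d\ge11$.

\begin{thm}\label{thm:blowup}
Let $m=1$ and $n=d-3\ge1$. There is $w_0\ge0$ with $w_0/(r^ns)\in C_c^\infty(\R^d)$ and $\bv_0\in H^\infty(\R^d)$ whose maximal smooth solution on $[0,T^*)$ has the following properties. There are functions $R(t)\to\infty$ and $a(t)\simeq R(t)^{-3n/7}$ such that
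\[
\Big(\frac{w}{15r^ns}\Big)\big(t,R(t)+a(t)x,\,a(t)y\big)\longrightarrow \one_{\{x^2+y^2<1\}}\quad\text{in }L^1_{\rm loc}\text{ as }t\to T^*,
\]
and $L(t)\ge R(t)$, $\|w(t)\|_{L^\infty}\gtrsim R(t)^{4n/7}$. Moreover,
\begin{enumerate}
\item if $d\le9$, then $T^*=\infty$ and $R(t)\simeq(1+t)^{7/(10-d)}$;
\item if $d=10$, then $T^*=\infty$ and $\log R(t)\simeq 1+t$;
\item if $d\ge11$, then $T^*<\infty$ and $R(t)\simeq(T^*-t)^{-7/(d-10)}$. In particular,
\[
\|w(t)\|_{L^\infty}\gtrsim (T^*-t)^{-4(d-3)/(d-10)} .
\]
\end{enumerate}
\end{thm}

\begin{remark}
For $w_0\le0$, exchange $(r,n)$ and $(s,m)$. Thus all single-signed, compactly supported data with bounded relative vorticity are global \emph{if and only if} $d\le10$. For $d=4,5,6$, Theorem \ref{thm:global} bounds the vorticity by $t^{7/3}$, $t^{21/5}$ and $t^7$. The data in Theorem \ref{thm:blowup} satisfy every hypothesis of \cite[Theorem 1.2]{EL} other than the restriction on $d$.
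\end{remark}

\begin{remark}
We do not settle the sign-changing case for $7\le d\le10$, where the dipole model in \cite{EL} suggests blow-up. We also do not prove blow-up for $m\ge2$, $n>3m+4$. The optimal rate obtained here is that of $L(t)$ for $m=1$; our upper and lower bounds for $\|w(t)\|_{L^\infty}$ do not match.
\end{remark}

\subsection{Literature review}

\subsubsection{Axisymmetric solutions in 3D}
Smooth axisymmetric flows without swirl are global \cite{UY}. Childress \cite{Ch} predicted that their vorticity grows at most like $t^{4/3}$, and Childress, Gilbert and Valiant \cite{CGV} proposed that an \emph{eroding} dipole attains this rate. The upper bound was proved in \cite{LJ}; see also \cite{SWZ,EY}.

The work closest to Theorem \ref{thm:blowup} is that of del Pino, Juneman, Musso and Wei \cite{DJMW}, who constructed a global patch solution attaining the rate $t^{4/3}$. Their profile is the Sadovskii dipole, and their proof uses gluing, a computer-assisted nondegeneracy theorem and a degree argument. We share with \cite{CGV,DJMW} the erosion mechanism, and with \cite{DJMW} the use of a weighted norm along the boundary and of a bound on the height of the wake. Our profile is Hill's vortex \cite{Hill}, for which the linear estimate can be checked by hand. Moffatt and Moore \cite{MM} described its linearized dynamics through Legendre expansions. Its orbital stability and filamentation are proved in \cite{Choi,CJ}.

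\subsubsection{High dimensions and singularity formation}
Axisymmetric flows without swirl, with compactly supported and bounded relative vorticity, are global for $d\le6$ \cite{LJ,SWZ}, and for all $d$ if the vorticity has one sign \cite{Lim}. Theorem \ref{thm:blowup} shows that the last statement has no bi-rotational analogue. Bi-rotational flows were studied in \cite{KY,CJL,JL,EL}. Khesin and Yang \cite{KY} found finite-time collapse in a formal point vortex model. Jeong and Lim \cite{JL} proved that the support of a patch is unbounded in time, and left the growth of $\|w\|_{L^\infty}$ open.

Without swirl, blow-up is known for H\"older continuous vorticity \cite{El,SWZZ}. Blow-up from smooth data in three dimensions was obtained recently by multiscale cascades, first without axial symmetry \cite{OAI,ABC} and then with swirl \cite{SWZs}. To our knowledge, Theorem \ref{thm:blowup} is the first example with smooth data and no swirl.

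\subsection{Key ideas}

\subsubsection{A vortex travelling along an axis}
Place a blob of radius $a$ and unit relative vorticity at $(R,0)$. Its speed is of order $R^na^{m+1}$ and its energy is of order $R^{3n}a^{3m+4}$. If it keeps its energy, then $a\sim R^{-3\nu}$ and $dR/dt\sim R^\nu$. This model explains the threshold $\nu=1$. Theorem \ref{thm:global} shows that no single-signed solution spreads faster; its proof is a confinement argument in the spirit of \cite{ISG,Lim}. The volume $R^na^{m+2}\sim R^{-2\nu}$ of the blob tends to zero, so the blob must shed fluid.

\subsubsection{Measuring the distance from steadiness}
For $m=1$ the rescaled problem is a perturbation, of size $\eps=a/R$, of the 3D axisymmetric equation. We add an explicit term of order $\eps$ to the stream function of the \emph{solution itself} and obtain a function $\Phi$. We then compare the relative vorticity with $\one_{\{\Phi>0\}}$. This needs no estimate on the regularity of the vortex boundary, and an approximate solution is needed only at the initial time.

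\subsubsection{A weighted estimate and the exclusion of entrainment}
The discrepancy is swept from the front of the vortex to its rear. We measure it by a quantity $N$ with a weight that decreases along this motion, and we prove $N\ll\eps^{3/2}$. The weight is modelled on that of Pego and Weinstein \cite{PW}, and the choice of unknown resembles Martel's dual problem \cite{Ma}. By interpolation, $\Phi$ then varies by $o(\eps)$ along the boundary particles. This is less than the erosion flux, so the vortex never takes in irrotational fluid.

\subsection{Organization}
Section \ref{sec:BS} contains the Biot--Savart law and a virial estimate. Theorem \ref{thm:global} is proved in Section \ref{sec:global}. In Section \ref{sec:hill} we rescale the equation and prove the time-independent estimates near Hill's vortex. Theorem \ref{thm:blowup} is proved in Section \ref{sec:blowup}.

\section{The Biot--Savart law}\label{sec:BS}

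Let $\Delta_{d+4}$ be the Laplacian on $\R^{n+3}\times\R^{m+3}$. The velocity is given by
\begin{equation}\label{eq:BS}
F=r(-\Delta_{d+4})^{-1}\Big[\frac w{rs}\Big],\qquad u^r=(m+1)F+s\rd_sF,\qquad u^s=-s\Big(\rd_rF+\frac nrF\Big);
\end{equation}
see \cite{JL,EL}, whose stream function is $-sF$. For $H=r^nF$ this gives
\begin{equation}\label{eq:H}
w=-s\,\rd_r(r^{-n}\rd_rH)-r^{-n}\big((m+2)\rd_sH+s\,\rd_s^2H\big).
\end{equation}
Integration by parts gives the following forms of the conserved energy:
\begin{equation}\label{eq:E}
E=\iint_\Pi r^ns^m|u|^2=\iint_\Pi r^ns^{m+1}Fw=\iint_\Pi r^{-n}s^{m+2}|\nb H|^2=c\,\|\nb(F/r)\|_{L^2(\R^{d+4})}^2 .
\end{equation}
Integrals over $\Pi$ are taken with respect to $dr\,ds$. The integral $\iint_\Pi w$ is also conserved.

\begin{lem}\label{lem:virial}
Let $\Theta\in C_c^\infty(\R^2)$, $R>0$ and $\Xi=r^{n+1}s^{m+1}\Theta(r^2/R^2,s^2/R^2)$. Then $|\frac d{dt}\iint_\Pi\Xi w|\le C_\Theta E$. In particular,
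\[
J(t):=\iint_\Pi r^{n+1}s^{m+1}w\le J(0)+CEt .
\]
\end{lem}

\begin{proof}
The field $\ba=r^{-n}s^{-m}(\rd_s\Xi\,\mathbf e_r-\rd_r\Xi\,\mathbf e_s)$ is smooth, compactly supported and divergence-free in $\R^d$, and $|\nb\ba|\le C_\Theta$. We have $\iint_\Pi\Xi w=c\int\ba\cdot\bv$, and $\frac d{dt}\int\ba\cdot\bv=\int\nb\ba:\bv\otimes\bv$ by \eqref{eq:euler}. For the last claim, take $\Theta=1$ near the origin and let $R\to\infty$.
\end{proof}

\section{Global wellposedness when $n\le3m+4$}\label{sec:global}

Let $w_0$ be as in Theorem \ref{thm:global}. In this section constants may depend on $w_0$. By \cite[Proposition 3.1]{JL}, there is a unique local solution with bounded relative vorticity, and it can be continued as long as $L(t)$ is bounded.

\begin{lem}\label{lem:Fbound}
For $r\ge1$ and $s\ge0$ we have $F\lesssim r^\nu$.
\end{lem}

\begin{proof}
Fix a point of $\R^{d+4}$ with radii $(r,s)$, and let $A_\ell$ be the average of $F/r$ over the ball of radius $\ell$ around it. This ball has at least $c(1+r/\ell)^{n+2}(1+s/\ell)^{m+2}$ disjoint rotated copies. So \eqref{eq:E} and Poincar\'e's inequality give $|A_\ell-A_{2\ell}|\lesssim r^{-(n+2)/2}(s+\ell)^{-(m+2)/2}$. We sum over dyadic scales and use $|\Delta_{d+4}(F/r)|\lesssim r^{n-1}s^{m-1}$. For $\ell\le1$ this yields
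\[
F\lesssim \ell^2r^n(s+\ell)^{m-1}+r^{-n/2}(s+\ell)^{-(m+2)/2}\log(2+s/\ell).
\]
Take $a=r^{-3\nu}$ and $\ell=a(1+s/a)^{-(m-1)/2}$. Then $s+\ell\simeq s+a$, and the right side is at most $C(r^na^{m+1}+r^{-n/2}a^{-(m+2)/2})=2Cr^\nu$.
\end{proof}

\begin{lem}\label{lem:confine}
Let $dR/dt=C_0R^\nu$ and $R(0)=1+L(0)$, with $C_0$ large. Then $\iint_{\{r\ge2R\}}r^dw\lesssim R$.
\end{lem}

\begin{proof}
Put $z=r/R$, $\vartheta(z)=(z-1)_+^{m+1}$ and $\Theta(z)=\int_0^z\zeta^n\vartheta(\zeta)\,d\zeta$. Since $\Theta'/z^{d-1}$ is nondecreasing, $z\Theta'\ge d\,\Theta$. Hence
\[
\frac d{dt}\Big(R^{d-1}\iint_\Pi\Theta w\Big)\le R^{d-2}\iint_\Pi\Big[(m+1)F-\frac{C_0}dR^\nu z\Big]\Theta'w+R^m\iint_\Pi\vartheta\,s\,\rd_sH\,w .
\]
For $z\ge1$, Lemma \ref{lem:Fbound} and $\nu\le1$ give $F\lesssim R^\nu z$. So the first term is nonpositive if $C_0$ is large. By \eqref{eq:H} and integration by parts,
\[
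\iint_\Pi\vartheta\,s\,\rd_sH\,w=\iint_\Pi r^{-n}s\Big[\frac sR\,\vartheta'\,\rd_rH\,\rd_sH-\vartheta\big((\rd_rH)^2+(m+1)(\rd_sH)^2\big)\Big].
\]
There are no boundary terms, because $F/r$ decays like $|\mathbf x|^{-d-2}$. Young's inequality gives $(s/R)\vartheta'\le\vartheta+C(s/R)^{m+1}$, so the last integral is at most $CER^{-m-1}$ by \eqref{eq:E}. Since $\int_0^\infty R^{-1}dt<\infty$, the quantity $R^{d-1}\iint_\Pi\Theta w$ stays bounded. Finally, $\Theta\gtrsim z^d$ for $z\ge2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
As observed in \cite{JL}, integration by parts gives
\[
\frac1{m+1}\frac d{dt}\iint_\Pi s^{m+1}w=-n\iint_\Pi\frac{s^m}r(u^r)^2-\frac12\int_0^\infty s^mu^s(t,0,s)^2\,ds\le0 .
\]
Suppose that $L\ge8R$ at some time, and let $\Omega=\{|(r,s)|\ge L/2\}$. On $\Omega$, either $r\ge L/3\ge2R$ or $s\ge L/3$. By Lemmas \ref{lem:virial} and \ref{lem:confine}, and since $R\gtrsim1+t$,
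\[
\iint_\Omega w^2\lesssim\iint_\Omega r^ns^mw\lesssim L^{-2}\iint_{\{r\ge2R\}}r^dw+L^{-1}\iint_\Pi(1+r^{n+1})s^{m+1}w\lesssim1 .
\]
By \cite[Lemma 4.2]{EL}, $|u(z)|\lesssim\iint_\Pi w(\bar z)|z-\bar z|^{-1}d\bar z$ for $z\in\Pi$. Let $3L/4\le|z|\le L$, and treat separately the regions $\Pi\setminus\Omega$, $\{|z-\bar z|\le L^{-d}\}$ and the rest. We get
\[
|u(z)|\lesssim L^{-1}+L^{-d}\|w\|_{L^\infty}+\|w\|_{L^2(\Omega)}(\log L)^{1/2}\lesssim L^\nu ,
\]
because $\|w\|_{L^\infty}\lesssim L^{d-2}$ by \eqref{eq:transport}. Thus the upper right derivative of $\max(L,8R)$ is at most $C\max(L,8R)^\nu$. This proves the bounds, and hence global existence.
\end{proof}

\section{The equation near Hill's vortex}\label{sec:hill}

From now on $m=1$ and constants depend only on $n$. We write $w=15r^ns\,\xi$, where $0\le\xi\le1$.

\subsection{The moving frame}
Given positive $C^1$ functions $R(t)$ and $a(t)$, set
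\[
r=R+ax,\qquad s=ay,\qquad d\tau=R^na\,dt,\qquad \eps=a/R,\qquad \lambda=1+\eps x .
\]
A dot denotes $d/d\tau$. Define $\beta$ and $b$ by
\begin{equation}\label{eq:frame}
\dot R=(2+\beta)a,\qquad \dot a=-\big(\tfrac{6n}7\eps+b\big)a .
\end{equation}

We regard functions and vector fields in $(x,y)$ as $O(4)$-symmetric objects on $\R^5$, with $X=(x,Y)$ and $y=|Y|$. We write
\[
\vr=|X|,\qquad \omega=X/\vr\in\Sp^4,\qquad \mu=x/\vr,\qquad \sigma=\sqrt{1-\mu^2},\qquad p=\sqrt{1+\mu}.
\]
Thus $y^2=\vr^2p^2(1-\mu)$, and $p$ is proportional to the distance from $\omega$ to the rear pole $-e_x$. A bar denotes evaluation at the integration variable $\bar X$, and $D=|X-\bar X|$, $\delta=|\omega-\bar\omega|$. The Newton kernel is $\Gamma=(8\pi^2\vr^3)^{-1}$.

The divergence in $\R^5$ is $\dv$, and $\dv_3\ba=\dv\ba-2\ba^y/y$ is the divergence for the measure $y^{-2}dX$. The field
\[
\cV[f]=(2f+y\rd_yf)e_x-y\rd_xf\,e_y
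\]
satisfies $\dv_3\cV[f]=0$ and $\cV[f]\cdot\nb(y^2f)=0$. We divide $F$ by $R^na^2$ and keep its name. Then \eqref{eq:transport} and \eqref{eq:BS} become
\begin{equation}\label{eq:V}
D_\tau\xi:=(\rd_\tau+V\cdot\nb)\xi=0,\qquad V=\cV[F]-\frac{n\eps F}{\lambda}\,ye_y-(2+\beta)e_x+\big(\tfrac{6n}7\eps+b\big)X .
\end{equation}

To find $F$, we integrate the Newton kernel in \eqref{eq:BS} over the sphere $\Sp^{n+2}$ of the first factor. For $e,\bar e\in\Sp^{n+2}$ the squared distance is $D^2+\eps^{-2}\lambda\bar\lambda|e-\bar e|^2$. Writing this as $D^2(1+z^2)$, we obtain $F=\int\cK(X,\bar X)\bar\xi\,d\bar X$ with
\[
\cK=15\frac{\bar\lambda^{3n/2}}{\lambda^{n/2}}\,\Gamma(X-\bar X)\,k\Big(\frac{\eps^2D^2}{\lambda\bar\lambda}\Big),\qquad
k(\varsigma)=c_n\int_0^\infty\frac{z^{n+1}(1-\varsigma z^2/4)_+^{n/2}}{(1+z^2)^{(n+5)/2}}\,dz,\qquad k(0)=1 .
\]
We call $\int\cK\bar\zeta\,d\bar X$ the \emph{potential} of $\zeta$. The function $k$ is positive, with $|k-1|+\varsigma|k'|\lesssim\varsigma$ and $k+\varsigma|k'|\lesssim(1+\varsigma)^{-(n+2)/2}$. Since $\eps D\ge|\lambda-\bar\lambda|$, it follows that for $\frac12\le\lambda\le2$
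\begin{gather}
\cK+D|\nb\cK|\lesssim\bar\lambda^{2n+1}D^{-3}\qquad(0<\bar\lambda\le2),\label{eq:K1}\\
\cK=15\,\Gamma(X-\bar X)\big(1+\tfrac n2\eps(3\bar x-x)\big)+O\big(\eps^2(1+\vr)^2D^{-3}\big)\qquad(\bar\vr\le5).\label{eq:K2}
\end{gather}
The gradient of the error in \eqref{eq:K2} obeys the same bound with $D^{-4}$ in place of $D^{-3}$.

\subsection{Hill's vortex and the erosion flux}
Let $B$ be the unit ball. The function $\vp_*=15\,\Gamma*\one_B$ equals $(5-3\vr^2)/2$ in $B$ and $\vr^{-3}$ outside. Hill's velocity $V_*=\cV[\vp_*-1]$ is Lipschitz on bounded sets and vanishes at $\pm e_x$. On $\Sp^4$ it equals $-3\sigma^2\rd_\mu$, and $\dv V_*=6\mu$ there. For any field $\ba$,
\begin{equation}\label{eq:mu}
\ba\cdot\nb\mu=\sigma^2\vr^{-1}(\ba^x-x\ba^y/y).
\end{equation}
For $\ba=V_*$ the bracket is $2\vp_*-2+\vr\rd_\vr\vp_*$. This equals $-3$ at $\vr=1$ and is at most $-\frac38$ for $\vr\ge\frac34$.

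The terms of order $\eps$ in \eqref{eq:V} and \eqref{eq:K2}, evaluated at $\xi=\one_B$, form the locally Lipschitz field
\[
Z=\cV\big[F^1[\one_B]\big]-n\vp_*\,ye_y+\tfrac{6n}7X,\qquad F^1[\zeta]=\tfrac{15n}2\big(3\,\Gamma*(x\zeta)-x\,\Gamma*\zeta\big).
\]
Outside $B$ we have $15\,\Gamma*(x\one_B)=\frac37x\vr^{-5}$, so $F^1[\one_B]=n\mu/7$ on $\Sp^4$. Also $\cV[f]\cdot\omega=-\rd_\mu(\sigma^2f)$ on $\Sp^4$. Hence, on $\Sp^4$,
\begin{equation}\label{eq:g}
Z\cdot\omega=\tfrac{2n}7(5\mu^2-1)=-g'(\mu),\qquad g(\mu):=\tfrac{2n}{21}(1-\mu)(5\mu^2+5\mu+2).
\end{equation}
Since $d\omega=|\Sp^3|\sigma^2d\mu$ for functions of $\mu$, we have
\begin{equation}\label{eq:gprop}
g\simeq1-\mu,\qquad \int_{\Sp^4}g'\,d\omega=0,\qquad\int_{-1}^1\mu g\,d\mu=0 .
\end{equation}
Let $Z_1$ be a smooth field equal to $-\cV[g/y^2]=g'(\mu)X/\vr^3$ for $\vr\ge\frac12$. Then $Z+Z_1$ is tangent to $\Sp^4$.

\subsection{Potentials of thin layers}
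We use three elementary bounds. First,
\begin{equation}\label{eq:sphere}
\int_{\Sp^4}\delta^{-i}\,\bar p^{\,-j}\,d\bar\omega\lesssim p^{4-i-j}\qquad(0<i,j<4<i+j).
\end{equation}
Second, for any infinite cylinder $\mathcal Z$ of radius $\kappa$ around a line,
\begin{equation}\label{eq:cyl}
\int_{\mathcal Z}D^{-3}d\bar X\lesssim\kappa^2,\qquad\int_{\mathcal Z}D^{-4}d\bar X\lesssim\kappa .
\end{equation}
Third, let $D_0=|(x,y)-(\bar x,\bar y)|$. Then $D\le D_0+2\bar y$, and integration over the direction of $\bar Y$ gives
\begin{equation}\label{eq:S3}
\int_{\Sp^3}D^{-4}\lesssim D_0^{-1}(D_0+\bar y)^{-3}.
\end{equation}

For small $\gamma>0$ define
\[
\cL_\gamma=\{\tfrac34\le\vr\le5:\ p^2|\vr-1|\le\gamma\},\qquad p_\gamma=p+\gamma^{1/3}.
\]
This set is a thin shell with a tube attached at the rear pole. Its volume is $O(\gamma)$. Its parts in $\{p\lesssim\gamma^{1/3}\}$ and in $\{\vr\ge\frac32\}$ have volumes $O(\gamma^{5/3})$ and $O(\gamma^2)$.

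\begin{lem}\label{lem:layer}
For $0<\vr\le5$,
\[
\int_{\cL_\gamma}\frac{d\bar X}{D^3}\lesssim\frac\gamma{p_\gamma},\qquad
\int_{\cL_\gamma}\frac{d\bar X}{\bar p_\gamma D^3}\lesssim\frac\gamma{p_\gamma^2},\qquad
\int_{\cL_\gamma}\frac{d\bar X}{D^4}\lesssim\frac{\gamma|\log\gamma|}{p_\gamma^2}.
\]
\end{lem}

\begin{proof}
We have $D\gtrsim\delta$. The part where $\bar p\le\gamma^{1/3}$ lies in a cylinder of radius $C\gamma^{1/3}$. For this part, use \eqref{eq:cyl} if $p\le2\gamma^{1/3}$; otherwise use $D\gtrsim p$ and the volume bound.

Every other ray from the origin meets $\cL_\gamma$ in a set of length $O(\gamma/\bar p_\gamma^2)$. Estimate \eqref{eq:sphere} remains valid with $p_\gamma$ in place of $p$, and this gives the first two bounds. For $(i,j)=(4,2)$ it holds on $\{\delta\ge\gamma\}$ with an extra factor $|\log\gamma|$. The rays with $\delta\le\gamma$ contribute $O(\gamma)$ by \eqref{eq:cyl}.
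\end{proof}

\subsection{A weighted inequality for the linearized problem}
Let $Sf$ be the restriction of $\Gamma*(f\,d\omega)$ to $\Sp^4$. The operator $S$ multiplies spherical harmonics of degree $j$ by $1/(2j+3)$. Set
\[
W=\frac{1+\mu}{1-\mu},\qquad
\mathsf k=\frac{15}2\Big[\nb\Gamma(X-\bar X)\cdot(W\bar V_*-\bar WV_*)-\Gamma(X-\bar X)\big(W\,\overline{\dv V_*}+\bar W\dv V_*\big)\Big].
\]
Both $W$ and $1/W$ are integrable on $\Sp^4$.

\begin{lem}\label{lem:linear}
\textup{(i)} If $X$ and $\bar X$ lie in $\{|\vr-1|\le\min(\sigma,\frac14)\}$, then
\[
|\mathsf k|\lesssim(W\bar W)^{1/2}\big(\delta^{-3}+(\delta\sigma\bar\sigma)^{-1}\big).
\]
The kernel $\delta^{-3}$ is integrable on $\Sp^4$, and $(\delta\sigma\bar\sigma)^{-1}\in L^2(\Sp^4\times\Sp^4)$. Hence $Q(f)=\iint_{\Sp^4\times\Sp^4}\mathsf kf\bar f$ is a bounded form on $L^2(Wd\omega)$.

\textup{(ii)} There is $K>0$ such that for all $f=f(\mu)\in L^2(Wd\omega)$,
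\[
Q(f)\le\frac{35}4\int Wf^2d\omega+K\Big(\int Wf\,d\omega\Big)^2+K\Big(\int\mu f\,d\omega\Big)^2 .
\]
\end{lem}

\begin{proof}
(i) We may assume $\sigma\le\bar\sigma$. Since $V_*$ is Lipschitz and $|V_*(X)|\lesssim\sigma$, we have $|\mathsf k|\lesssim\delta^{-3}(W+\bar W)+\delta^{-4}\sigma|W-\bar W|$. Moreover,
\[
\frac{W+\bar W}{(W\bar W)^{1/2}}=\frac{2(1-\mu\bar\mu)}{\sigma\bar\sigma}\lesssim1+\frac{\delta^2}{\sigma\bar\sigma},\qquad
\frac{|W-\bar W|}{(W\bar W)^{1/2}}=\frac{2|\mu-\bar\mu|}{\sigma\bar\sigma}\lesssim\frac{\delta(\sigma+\delta)}{\sigma\bar\sigma}.
\]
The bound follows, using $2\delta^{-2}\sigma/(\sigma\bar\sigma)\le\delta^{-3}+(\delta\sigma\bar\sigma)^{-1}$. The square integrability follows from $\int\delta^{-2}\bar\sigma^{-2}d\bar\omega\lesssim\log(2/\sigma)$.

(ii) The two linear functionals are bounded on $L^2(Wd\omega)$. It therefore suffices to prove $Q(f)\le\frac{19}{20}\cdot9\int Wf^2$ when both vanish, since $\frac{19}{20}\cdot9<\frac{35}4$. Let $P_j$ be the Legendre polynomials and write
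\[
(1+\mu)f=\sum_{j\ge0}(2j+1)c_jP_j,\qquad\Sigma=\sum_{j\ge0}(2j+1)c_j^2 .
\]
Then $\int Wf^2d\omega=2|\Sp^3|\Sigma$. The two functionals are multiples of $c_0+c_1$ and of $3c_1-c_0-2c_2$.

We first compute $Q$ for a polynomial $f$. Put
\[
G=\sigma^2f=\sum_l(2l+1)G_lP_l,\qquad G_l=c_l-\frac{(l+1)c_{l+1}+lc_{l-1}}{2l+1}.
\]
On the sphere, $\dv_{\Sp^4}(V_*f)-f\dv V_*=-3G'$. Undoing the symmetrization in $\mathsf k$ and integrating by parts gives $Q(f)=-45\int Wf\,S[G']\,d\omega$. Now $P_l'$ is a spherical harmonic of degree $l-1$, so $S[G']=\sum G_lP_l'$. Also $(1+\mu)P_l'=lP_l+\sum_{j<l}(2j+1)P_j$. Therefore
\[
Q(f)=-90|\Sp^3|\,T,\qquad T=\sum_lG_lz_l,\qquad z_l=lc_l+\sum_{j<l}(2j+1)c_j .
\]
Collecting the coefficient of $c_j$ in the $G_l$ and using $z_l-z_{l-1}=l(c_l+c_{l-1})$, we find
\begin{equation}\label{eq:T}
T=-\sum_{j\ge0}\frac{c_j^2}{2j+3}+\sum_{j\ge0}\frac{2(j+1)^2c_jc_{j+1}}{(2j+1)(2j+3)}-2\sum_{j\ge1}\frac{c_j\sum_{i<j}(2i+1)c_i}{(2j-1)(2j+3)} .
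\end{equation}
By density, $Q=-90|\Sp^3|T$ holds for all $f$. We must show that $-5T\le\frac{19}{20}\Sigma$ when $c_1=-c_0$ and $c_2=-2c_0$.

In this case $\Sigma=24c_0^2+\Sigma'$, where $\Sigma'=\sum_{j\ge3}(2j+1)c_j^2$. The terms of $-5T$ that involve only $c_0,c_1,c_2$ add up to $\frac{24}7c_0^2$. The remaining terms of the first sum in \eqref{eq:T} contribute at most $\frac5{63}\Sigma'$. Those of the second contribute at most
\[
\tfrac{18}7\sum_{j\ge2}|c_jc_{j+1}|\le\tfrac{36}7c_0^2+\tfrac{18}{49}\Sigma'.
\]
For the third, use $|\sum_{i<j}(2i+1)c_i|\le j\Sigma^{1/2}$, $(2j-1)(2j+3)\ge4j^2$ and $\sum_{j\ge3}j^{-3}\le\frac2{25}$. Its contribution is at most
\[
\tfrac52\,\Sigma^{1/2}\sum_{j\ge3}\frac{|c_j|}j\le\tfrac52\,\Sigma\Big(\sum_{j\ge3}\frac1{2j^3}\Big)^{1/2}\le\tfrac12\Sigma .
\]
Altogether, $-5T\le\frac5{14}\cdot24c_0^2+\frac{197}{441}\Sigma'+\frac12\Sigma\le\frac{19}{20}\Sigma$.
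\end{proof}

\section{Construction of the eroding vortex}\label{sec:blowup}

We choose $R(0)$ and $a(0)$ so that $R(0)^{3n}a(0)^7=1$ and $\eps(0)=\eps_0$ is small. The symbol $o(1)$ denotes a quantity that tends to zero with $\eps_0$, uniformly in $\tau$. We write $\Lambda=\log(1/\eps)$.

\subsection{The modulation and the initial data}
Let $\chi$ and $\chi_0$ be smooth nonincreasing functions of $\vr$. They equal $1$ for $\vr\le4$ and $\vr\le\frac32$, and vanish for $\vr\ge5$ and $\vr\ge2$, respectively. On $\{0<\vr\le5\}$ define
\[
\vp=15\,\Gamma*(\chi\xi),\qquad\Phi=y^2(\vp-1)+\eps g(\mu),\qquad\phi=\Phi/y^2,\qquad\eta=\xi-\one_{\{\Phi>0\}} .
\]
Inequalities involving $\Phi$ are understood after division by $1-\mu$. This makes sense on the axis, because
\begin{equation}\label{eq:Phi}
\frac\Phi{1-\mu}=\vr^2p^2(\vp-1)+\eps\,\frac g{1-\mu}
\end{equation}
is continuous for $\vr>0$. We also set
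\[
N^2=\int\chi_0W|\eta||\phi|\,dX,\qquad\cC=\int x\chi\xi\,dX,\qquad\cR=\eps^{5/3}\Lambda^2\,\frac{1-\mu}{p_\eps}.
\]
The function $\cR$ will bound all the error terms.

With $K$ from Lemma \ref{lem:linear}, we close the system \eqref{eq:frame} by
\begin{equation}\label{eq:mod}
b=K\int\chi_0W\eta\,dX,\qquad\beta\int\xi\,\rd_x(x\chi)\,dX=\cC+\int\xi\dv\big(x\chi(V+\beta e_x)\big)dX .
\end{equation}
Note that $V+\beta e_x$ does not depend on $\beta$. The second equation says that $\dot\cC=-\cC$.

\begin{lem}\label{lem:data}
For small $\eps=\eps_0$ there is $\xi_0\in C_c^\infty(\{\vr<3\})$, with $0\le\xi_0\le1$, such that $\xi_0-\one_B$ is supported in $\cL_{C\eps}$ and
\[
\Phi\ge-C\cR\ \text{ on }\supp\xi_0,\qquad\Phi\le C\cR\ \text{ on }\supp(1-\xi_0)\cap\{\vr\le2\}.
\]
\end{lem}

\begin{proof}
Let $f_0=g/(3\sigma^2)$. Then $0\le f_0\lesssim p^{-2}$, and $f_0$ has no component of degree one by \eqref{eq:gprop}. By \eqref{eq:sphere}, $|Sf_0|\lesssim p^{-1}\in L^2(\Sp^4)$. So we can define $f_1=(1-5S)^{-1}5Sf_0\in L^2$. The function $f=f_0+f_1$ satisfies $f_1=5Sf$. Iterating this identity, and using that $S^3$ maps $L^2$ to $L^\infty$, gives $|f_1|\lesssim p^{-1}$. Put
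\[
\Phi_0=y^2\big(\vp_*-1+3\eps f_1(\omega)\big)+\eps g,\qquad\Omega=\{\vr\le\tfrac34\}\cup\{\tfrac34\le\vr\le\tfrac52,\ \Phi_0>0\}.
\]
Then $\one_\Omega-\one_B$ is supported in $\cL_{C\eps}$. Write $\ft_0=\eps/p^2$. On a ray where $\ft_0$ is small, $\Omega$ ends at $\vr=1+\eps f+O(\ft_0^2)$.

Let $X\in\cL_{C\eps}$. We compare $15\,\Gamma*(\one_\Omega-\one_B)(X)$ with $15\eps Sf(\omega)=3\eps f_1(\omega)$ ray by ray. The ray in the direction $\bar\omega$ contributes to the difference at most
\[
C\,\bar\ft_0\,\delta^{-3}\min\big(1,(\ft_0+\bar\ft_0)/\delta\big)\lesssim\bar\ft_0(\ft_0+\bar\ft_0)^{2/3}\delta^{-11/3}.
\]
By \eqref{eq:sphere} the difference is $O(\eps^{5/3}p^{-3})$. It is also $O(\eps/p)$, since each of the two terms is. Hence the function $\Phi$ associated with $\one_\Omega$ satisfies $|\Phi-\Phi_0|\lesssim\cR$ on $\cL_{C\eps}$. If $C$ is large, both $\Phi$ and $\Phi_0$ have the sign of $1-\vr$ at the remaining points of $\{\frac34\le\vr\le5\}$, and $\Phi>0$ for $\vr\le\frac34$. This gives the two inequalities for $\one_\Omega$, the second one for $\vr\le\frac52$.

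Let $\xi_0$ be a radial mollification of $\one_\Omega$ at scale $\eps^3$. This changes $\vp$ by $O(\eps^3)$. Since \eqref{eq:Phi} is uniformly Lipschitz for $\frac12\le\vr\le5$, the inequalities persist.
\end{proof}

The datum $\xi_0$ is a smooth function of $(r,s^2)$ supported away from $r=0$. So the vorticity tensor belongs to $C_c^\infty(\R^d)$, and $\bv_0\in H^\infty$. We consider the corresponding smooth solution. Note that $|\cC(0)|\lesssim\eps_0$ and $E\simeq1$.

\subsection{The bootstrap assumptions}
Let
\[
h=\eps^{21/20},\qquad q(\mu)=\int_\mu^1(1+z)^{-3/4}dz\simeq1-\mu .
\]
By \eqref{eq:Phi} there is a constant $C_1$ such that, whenever $|\vp-\vp_*|\le\eps^{1/2}$,
\begin{equation}\label{eq:tube}
\{\tfrac32\le\vr\le5,\ \Phi\ge-2hq\}\subset\{x\le-1,\ y\le C_1\eps^{1/2}\}.
\end{equation}
Set $\ell=c_*/(2C_1\eps^{1/2})$, where the small constant $c_*$ is fixed in Lemma \ref{lem:wake}. Until the end of Section \ref{sec:entrain} we assume that the following hold on an interval $[0,\tau_1]$.
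\begin{itemize}
\item[(B1)] In $\{0<\vr\le2\}$, we have $\Phi\ge-2hq$ on $\supp\xi$ and $\Phi\le2hq$ on $\supp(1-\xi)$.
\item[(B2)] On $\supp\xi\cap\{\vr\ge2\}$, we have $x\le0$ and $y(x+\ell)\le2c_*$.
\item[(B3)] $|\vp-\vp_*|\le\eps^{1/2}$ for $\vr\le5$, and $N\le\eps^{8/5}$, $|\beta|\le\eps^{1/2}$, $|b|\le\eps^{3/2}$.
\end{itemize}
By \eqref{eq:frame} and (B3), $\dot\eps\simeq-\eps^2$ and $\frac d{d\tau}\log(R^{3n}a^7)=3n\eps\beta-7b=O(\eps^{3/2})$. Therefore
\begin{equation}\label{eq:scales}
R^{3n}a^7=1+O(\eps_0^{1/2}),\qquad\frac{dR}{dt}\simeq R^{n/7},\qquad\eps\simeq R^{-1-3n/7},\qquad|\cC|\lesssim\eps .
\end{equation}

\begin{lem}\label{lem:position}
There is a constant $M$ such that, within $\{\vr\le5\}$, the supports of $\xi-\one_B$ and $\eta$ and the set $\{|\Phi|\le2hq\}$ lie in $\cL:=\cL_{M\eps}$. Consequently, for $\vr\le5$,
\begin{equation}\label{eq:phi}
|\vp-\vp_*|\lesssim\eps/p_\eps\le\eps^{2/3},\qquad|\nb(\vp-\vp_*)|\lesssim\eps\Lambda/p_\eps^2\le\eps^{1/3}\Lambda .
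\end{equation}
\end{lem}

\begin{proof}
Let $\gamma=\sup_{\vr\le5}p^2|\vp-\vp_*|\le2\eps^{1/2}$. By \eqref{eq:Phi}, (B1) and (B2), the three sets lie in $\cL_{C(\gamma+\eps)}$, with $C$ independent of $c_*$. It suffices to show $\gamma\lesssim\eps$; then \eqref{eq:phi} follows from Lemma \ref{lem:layer}.

Suppose not. Then there is a sequence of configurations with $\eps\to0$ and $\gamma/\eps\to\infty$. The radial projections of the measures $\gamma^{-1}(\chi\xi-\one_B)dX$ have densities $O(p^{-2})$. Along a subsequence, these measures converge weakly to a measure $f\,d\omega$ on $\Sp^4$ with $|f|\lesssim p^{-2}$. Moreover $\gamma^{-1}(\vp-\vp_*)\to15\,\Gamma*(f\,d\omega)$ uniformly on each set $\{p\ge c\}$, because the rays with $\delta\le\kappa$ contribute $O(\kappa/c^2)$.

Fix a ray with $p>0$. Where it meets $\cL_{C\gamma}$ we have $\vp-1=-3(\vr-1)+15\gamma Sf+o(\gamma)$. By (B1), $\xi$ passes from $1$ to $0$ within distance $o(\gamma)$ of $\vr=1+5\gamma Sf$. Hence $f=5Sf$, so $f$ is a multiple of $\mu$. The bound $|\cC|\lesssim\eps$ gives $\int\mu f\,d\omega=0$, so $f=0$.

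On the other hand, $p^2|\vp-\vp_*|\lesssim\gamma p$ by Lemma \ref{lem:layer}. So the supremum defining $\gamma$ is attained in a fixed set $\{p\ge c\}$. This contradicts the uniform convergence to zero there.
\end{proof}

\subsection{The wake}
Let $F_w$ be the potential of $\xi_w=\xi\one_{\{\vr>3/2\}}$, and let $F_2$ be that of $(1-\chi)\xi$. Put $\cQ=\{\lambda\ge\frac12,\ y\le1/\eps\}$.

\begin{lem}\label{lem:wake}
If $c_*$ is small enough, then the following hold.
\begin{enumerate}
\item[(i)] $\int\lambda^{2n+1}\xi\,dX\lesssim\eps^{-1/3}$ and $\int_\cQ\xi\,dX\lesssim1$.
\item[(ii)] $F_w+(1+y)|\nb F_w|=o(1)$ for $|x|\le\ell$.
\item[(iii)] $F_2(0)\lesssim\eps^{3/2}$, and $|\nb F_2|\lesssim\eps^2$ for $\vr\le3$.
\item[(iv)] On $\supp\xi\cap\{\vr\ge2\}$ we have $x\le-1$ and $y(x+\ell)\le c_*$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By \eqref{eq:scales}, $J\simeq R^{1-n/7}\int\lambda^{2n+1}\xi\,dX$ and $J(0)+t\lesssim R$. The first bound follows from Lemma \ref{lem:virial}.

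For the second, fix $t$ and $R=R(t)$. Use Lemma \ref{lem:virial} with a cutoff $\Theta\ge0$ that equals $1$ for $R/2\le r\le2R$, $s\le R$, and vanishes for $r\le R/3$. Integrate from the time when the centre was at $R/4$, or from $0$ if $R\le4R(0)$. The elapsed time is $O(R^{1-n/7})$. The starting value is zero in the first case, by (B2), and $O(R^{1-n/7})$ in the second.

(ii) Let $\cE[\zeta]=\iint\lambda^{2n}\cK\zeta\bar\zeta$. By \eqref{eq:E}, $R^{3n}a^7\cE[\xi]$ is constant. By \eqref{eq:K2} and Lemma \ref{lem:position}, both $\cE[\xi-\xi_w]$ and the initial value of $\cE[\xi]$ are within $O(\eps_0)$ of $15\iint_{B\times B}\Gamma(X-\bar X)$. Since $\cK>0$, \eqref{eq:scales} gives $\cE[\xi_w]\lesssim\eps_0^{1/2}$. Hence the integral of $\xi_w$ over any ball of fixed radius centred in $\{|x|\le\ell\}$ is $o(1)$. Together with (i) and \eqref{eq:K1}, this proves (ii) for $y\le y_0$, for each fixed $y_0$.

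For large $y$ we use the following estimate, valid when $0\le\zeta\lesssim1$ and $\int\zeta\,dX=I$:
\[
\int\bar\zeta\,(D^{-3}+yD^{-4})\,d\bar X\lesssim(I/y)^{1/2}+Iy^{-3}.
\]
Indeed, $D^{-3}\le yD^{-4}+y^{-3}$, and the region $\bar y\le y/2$ contributes $O(Iy^{-3})$. In the other region, \eqref{eq:S3} bounds $\int\bar\zeta D^{-4}$ by $C\iint\bar\zeta D_0^{-1}d\bar x\,d\bar y\lesssim(Iy^{-3})^{1/2}$.

Apply this to the parts of $\lambda^{2n+1}\xi_w$ inside and outside $\cQ$. The first contributes $O(y^{-1/2})$. The second contributes $O(\eps^{1/3})$ if $y\ge1/(2\eps)$. If $y\le1/(2\eps)$, it lies at distance $\gtrsim1/\eps$ and contributes $O(\eps^{8/3})$. This proves (ii).

(iii) The part of $\supp((1-\chi)\xi)$ with $x\ge-\ell/2$ lies in a tube of radius $O(\eps^{1/2})$. It contributes $O(\eps^2)$ to both quantities. By (i) and \eqref{eq:K1}, the rest of $\cQ$ contributes $O(\ell^{-3})$ and $O(\ell^{-4})$, respectively. The complement of $\cQ$ contributes $O(\eps^{8/3})$.

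(iv) Consider a point with $\vr\ge2$ and $-\ell\le x\le0$. By \eqref{eq:K1}, \eqref{eq:K2} and Lemma \ref{lem:position}, the function $F-F_w-\vp_*$ is $O(\eps\vr^{-2})$ there, and its gradient is $O(\eps\vr^{-3})$. Also $2\vp_*+y\rd_y\vp_*\le\frac14$ and $\rd_x\vp_*\ge0$. So \eqref{eq:V} and (ii) give
\[
V^x\le-\tfrac32,\qquad V^y/y\le|\nb F_w|+C\eps .
\]

Let $z=x+\ell$, and suppose that $yz=c_*$ and $z\ge1$. By (B2) and \eqref{eq:tube}, the part of $\supp\xi_w$ with $|\bar x-x|\le z/2$ lies in a cylinder of radius $4c_*/z$. Hence \eqref{eq:cyl} and (i) give
\[
|\nb F_w|\le C_2c_*/z+Cz^{-4}+C\eps^3,
\]
with $C_2$ independent of $c_*$. Fix $c_*\le\min(1,1/(2C_2))$. Then $z|\nb F_w|\le1$ when $z$ exceeds a constant $z_0$. For $0<z\le z_0$ the same inequality follows from (ii). Since $\dot\ell=O(\eps^{1/2})$, we conclude that
\[
D_\tau(yz)=y\big(zV^y/y+V^x+\dot\ell\big)<0\qquad\text{when } yz=c_* .
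\]
A particle of $\supp\xi$ that leaves $\{\vr\le2\}$, or starts outside it, has $x\le-1$ and $yz\le c_*/2$ at that moment, by \eqref{eq:tube}. Assertion (iv) follows.
\end{proof}

\subsection{The equation for $\Phi$}
Put $\tilde\beta=\beta-2F_2(0)$. By \eqref{eq:V},
\begin{equation}\label{eq:expand}
V=\cV[\vp-1]+\eps Z+bX-\tilde\beta e_x+\cU,
\end{equation}
where
\[
\cU=\cV\big[F-\vp-\eps F^1[\one_B]-F_2(0)\big]-n\eps(F/\lambda-\vp_*)\,ye_y .
\]
For $\vr\le3$, the argument of $\cV$ here equals $\eps F^1[\chi\xi-\one_B]$ up to an error $O(\eps^2)$ in $C^1$. This follows from \eqref{eq:K2} and Lemma \ref{lem:wake}(iii). Since $y\lesssim p$, Lemma \ref{lem:layer} gives
\begin{equation}\label{eq:U}
|\cU|+|\dv_3\cU|\lesssim\eps^{5/3}\Lambda,\qquad|\cU^y|\lesssim\eps y\qquad(\vr\le3).
\end{equation}
For $\vr\le5$, both $\cU$ and $\dv\cU$ are bounded, by Lemma \ref{lem:wake}(ii).

It follows that for $\vr\le3$ the field $V+\beta e_x-V_*$ is $O(\eps^{2/3}\Lambda)$, with divergence $O(\eps^{2/3}\Lambda/y)$. Since $\int_B\dv(xV_*)=0$ and $|\cL|\lesssim\eps$, equation \eqref{eq:mod} yields
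\begin{equation}\label{eq:beta}
|\beta|+|\tilde\beta|\lesssim\eps^{2/3}\Lambda .
\end{equation}
For $\frac34\le\vr\le2$ we also obtain, from \eqref{eq:mu} and \eqref{eq:phi},
\begin{equation}\label{eq:flow}
V=V_*+o(1),\qquad|\dv_3V|\lesssim\eps,\qquad V\cdot\nb\mu=V_*\cdot\nb\mu+o(1)\sigma^2\le-c\sigma^2 .
\end{equation}
In particular, $V\cdot\omega>0$ on $\cL\cap\{\frac32\le\vr\le2\}$.

For a vector field $\ba$ write $A[\ba]f=15\,\Gamma*(\chi\,\ba\cdot\nb f)$. Then
\begin{equation}\label{eq:A}
|A[\ba]f|\lesssim\int_{\{\bar\vr\le5\}}|\bar f|\,\Big(|\bar\ba|D^{-4}+\big|\overline{\dv(\chi\ba)}\big|D^{-3}\Big)d\bar X .
\end{equation}
Split $\eta=\eta_1+\eta_2$, where $\eta_1=\eta\one_{\{|\vr-1|\le\sigma\}}$. On $\supp\eta_1$ we have $|\vr-1|\lesssim\eps^{1/3}$. The function $\eta_2$ is supported in the union of the \emph{front cap} $\{|X-e_x|\le C\eps\}$ and the \emph{rear part} $\cL\cap\{p\le C\eps^{1/3}\}$.

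\begin{lem}\label{lem:DPhi}
On $\cL\cap\{\vr\le2\}$,
\[
D_\tau\Phi=-y^2A[V_*]\eta_1+2by^2+O(\cR).
\]
In the rear part, $y^2|A[V_*]\eta_1|\lesssim\cR$ as well.
\end{lem}

\begin{proof}
We have $\rd_\tau\vp=-A[V]\xi$. The field $\cV[\vp-1]-\eps Z_1$ equals $\cV[\phi]$ for $\vr\ge\frac12$, so it annihilates $\one_{\{\Phi>0\}}$. The field $Z+Z_1$ annihilates $\one_B$. Hence \eqref{eq:expand} gives
\begin{align*}
A[V]\xi={}&A[V_*]\eta+A\big[\cV[\vp-\vp_*]-\eps Z_1\big]\eta+\eps A[Z+Z_1](\xi-\one_B)\\
&+A[\cU]\xi+bA[X]\xi-\tilde\beta A[e_x]\xi .
\end{align*}
The field in the second term is $O(\eps^{2/3}\Lambda)$, and its divergence is $O(\eps^{2/3}\Lambda/p_\eps)$. By \eqref{eq:A} and Lemma \ref{lem:layer}, the second and third terms are $O(\eps^{5/3}\Lambda^2/p_\eps^2)$. The fourth is $O(\eps^{5/3}\Lambda)$: use \eqref{eq:U}, the bound $\int_{\{\bar\vr\le3\}}D^{-3}\bar y^{-1}\lesssim1$, and the fact that $\cL\cap\{\vr\ge3\}$ has volume $O(\eps^2)$. The same volume bound gives
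\[
A[X]\xi=X\cdot\nb\vp-2\vp+O(\eps^2),\qquad A[e_x]\xi=\rd_x\vp+O(\eps^2).
\]
Therefore
\begin{equation}\label{eq:dt}
\rd_\tau\Phi=y^2\big(-A[V_*]\eta-b(X\cdot\nb\vp-2\vp)+\tilde\beta\,\rd_x\vp\big)+O(\cR).
\end{equation}

Next, $\cV[\phi]\cdot\nb\Phi=0$, so $V\cdot\nb\Phi=(\eps(Z+Z_1)+\cU+bX-\tilde\beta e_x)\cdot\nb\Phi$. For any field $\ba$,
\[
\ba\cdot\nb\Phi=y^2\big[\ba\cdot\nb\vp+2(\vp-1)\ba^y/y+\eps g'\vr^{-3}(\ba^x-x\ba^y/y)\big].
\]
On $\cL$ we have
\[
y^2\big(|\vr-1|+|\vp-1|+|\nb(\vp-\vp_*)|\big)\lesssim\eps\Lambda(1-\mu),
\]
and $|(Z+Z_1)\cdot\nb\vp_*|\lesssim|\vr-1|$ by tangency. Together with \eqref{eq:U} and \eqref{eq:beta}, this shows that
\[
V\cdot\nb\Phi=y^2\big(bX\cdot\nb\vp-\tilde\beta\,\rd_x\vp\big)+O(\cR).
\]
Adding \eqref{eq:dt}, and replacing $2b\vp y^2$ by $2by^2$ at the cost of $O(\cR)$, we get the asserted formula with $\eta$ in place of $\eta_1$.

It remains to treat $\eta_2$. By \eqref{eq:A}, the front cap contributes $O(\eps^2)$ to $A[V_*]\eta_2$, since $|V_*|\lesssim\eps$ there. For the rear part we use $|\bar V_*|\le|V_*|+CD$ and $|V_*|\lesssim p+|\vr-1|$. If $p\ge2C\eps^{1/3}$, then $|V_*|\lesssim p\lesssim D$. The contribution is then $O(\eps^{5/3}p^{-3})$, and it is $O(\cR)$ after multiplication by $y^2$. If $p\le2C\eps^{1/3}$, then $y^2|V_*|\lesssim\eps$. For \emph{any} $f$ with $|f|\le\one_\cL$, Lemma \ref{lem:layer} then gives
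\[
y^2|A[V_*]f|\lesssim y^2\big(|V_*|\eps^{1/3}\Lambda+\eps^{2/3}\big)\lesssim\eps^{4/3}\Lambda\lesssim\cR .
\]
This proves both assertions.
\end{proof}

\subsection{The weighted estimate}
Define the total thickness and the signed thickness along a ray by
\[
\ft(\omega)=\int\chi_0|\eta|(\vr\omega)\,d\vr,\qquad f(\omega)=\int\eta_1(\vr\omega)\,d\vr .
\]
Let $N^2=N_1^2+N_2^2$ be the splitting that corresponds to $\eta=\eta_1+\eta_2$.

Since $g\ge0$, we have $\rd_\vr\phi\le\rd_\vr\vp=\rd_\vr\vp_*+o(1)$. So $\rd_\vr\phi\le-c$ for $\frac34\le\vr\le2$, and $\rd_\vr\phi\le-3+o(1)$ for $|\vr-1|\lesssim\eps^{1/3}$. Also $|\eta|\le1$ and $\eta\phi\le0$. Integrating along rays, we obtain
\begin{equation}\label{eq:coercive}
\int W\ft^2d\omega\lesssim N^2,\qquad\big(\tfrac32-o(1)\big)\int Wf^2d\omega\le N_1^2 .
\end{equation}
By the Cauchy--Schwarz inequality and $\int_{-1}^1p_\eps^{-2}d\mu\lesssim\Lambda$, it follows that
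\begin{equation}\label{eq:CS}
|b|\lesssim N,\qquad\int\chi_0W|\eta|\,y^{-2}\cR\,dX\lesssim N\eps^{5/3}\Lambda^{5/2}.
\end{equation}
At $\tau=0$, Lemma \ref{lem:data} gives $|\Phi|\lesssim\cR$ on $\supp(\chi_0\eta)$. Hence
\begin{equation}\label{eq:N0}
N\lesssim\eps^{5/3}\Lambda^{5/2}\qquad\text{at }\tau=0 .
\end{equation}

\begin{lem}\label{lem:N}
We have $N\lesssim\eps^{5/3}\Lambda^{5/2}$ on $[0,\tau_1]$.
\end{lem}

\begin{proof}
Since $|\eta||\Phi|=\Phi_+-\xi\Phi$, we have $D_\tau(|\eta||\Phi|)=-\eta D_\tau\Phi$ along trajectories. Therefore
\begin{equation}\label{eq:dN}
\frac d{d\tau}N^2=\int|\eta||\phi|\dv_3(\chi_0WV)\,dX-\int\chi_0W\eta\,y^{-2}D_\tau\Phi\,dX .
\end{equation}
Here $V\cdot\nb\chi_0\le0$ on $\cL$, and $V\cdot\nb W=2W\sigma^{-2}V\cdot\nb\mu$. By \eqref{eq:flow}, the first term of \eqref{eq:dN} is at most $-(6-o(1))N_1^2-cN_2^2$.

In the second term we use Lemma \ref{lem:DPhi} and \eqref{eq:CS}. On the front cap, $|A[V_*]\eta_1|\lesssim\eps\Lambda$ by Lemma \ref{lem:layer}, and the integral of $W$ over the cap is $O(\eps^3)$. After symmetrization, the second term equals
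\[
\iint\mathsf k\,\eta_1\bar\eta_1\,dX\,d\bar X-\frac2Kb^2+O\big(N\eps^{5/3}\Lambda^{5/2}+\eps^4\Lambda\big).
\]

We claim that the double integral is $Q(f)+o(1)N^2$. Let $e(\omega,\bar\omega)$ be the supremum of
\[
(W\bar W)^{-1/2}\big|\vr^4\bar\vr^4\,\mathsf k(X,\bar X)-\mathsf k(\omega,\bar\omega)\big|
\]
over points of the two rays that satisfy $|\vr-1|\le\min(\sigma,C\eps^{1/3})$. It tends to zero almost everywhere as $\eps\to0$, and it is at most $C(\delta^{-3}+(\delta\sigma\bar\sigma)^{-1})$ by Lemma \ref{lem:linear}(i). The kernel $\delta^{-3}\one_{\{\delta<\kappa\}}$ has norm $O(\kappa)$ on $L^2(\Sp^4)$, and the rest of the majorant is square integrable. By dominated convergence, the operator with kernel $e$ has norm $o(1)$. The claim now follows from \eqref{eq:coercive}.

We next estimate the two functionals in Lemma \ref{lem:linear}(ii). The rays meeting $\supp\eta_2$ form a set of measure $o(1)$. So \eqref{eq:mod} and \eqref{eq:coercive} give
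\[
\int Wf\,d\omega=b/K+o(1)N .
\]
For the other functional, note that $\rd_x\phi=\rd_x\vp+\eps g'\vr^{-3}$. By antisymmetry, $\int\chi\xi\,\rd_x\vp\,dX=0$. By \eqref{eq:gprop}, $\int_Bg'\vr^{-3}dX=0$. Hence $\int\chi\xi\,\rd_x\phi\,dX=O(\eps^2)$. Also
\[
\int\chi\one_{\{\Phi>0\}}\rd_x\phi\,dX=-\int\phi_+\,\rd_x\chi\,dX=O(\eps^2),
\]
because $\phi_+\lesssim\eps/y^2$ and $y^2\lesssim\eps$ on the support of the integrand. Thus $\int\chi\eta\,\rd_x\phi\,dX=O(\eps^2)$. On $\cL$ the function $\rd_x\phi$ is bounded, and on $\supp\eta_1$ it equals $-3\mu+o(1)$. Since $\supp\eta_2$ has volume $O(\eps^{5/3})$, we obtain
\[
\int\mu f\,d\omega=o(1)N+O(\eps^{5/3}).
\]

Lemma \ref{lem:linear}(ii) and \eqref{eq:coercive} now give
\[
Q(f)\le\tfrac{35}6N_1^2+\tfrac2Kb^2+o(1)N^2+C\eps^{10/3}.
\]
Since $\frac{35}6<6$, we arrive at $\frac d{d\tau}N^2\le-cN^2+C\eps^{10/3}\Lambda^5$. The lemma follows from \eqref{eq:N0} and $|\dot\eps|\lesssim\eps^2$.
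\end{proof}

\subsection{Exclusion of entrainment}\label{sec:entrain}

\begin{lem}\label{lem:barrier}
Assumption \textup{(B1)} holds with $h$ in place of $2h$.
\end{lem}

\begin{proof}
We first show that, on $\cL\cap\{\vr\le2\}$,
\begin{equation}\label{eq:sup}
|A[V_*]\eta_1|\lesssim N^{2/3}p^{-3/2}.
\end{equation}
On $\supp\eta_1$ we have $|\bar V_*|\lesssim\bar\sigma\simeq\bar y$. By \eqref{eq:A} and \eqref{eq:S3},
\[
|A[V_*]\eta_1|\lesssim\iint\frac{\bar y^3\,|\bar\eta_1|}{D_0(D_0+\bar y)^2}\,d\bar x\,d\bar y .
\]
Moreover $p^{3/2}\bar y^3(D_0+\bar y)^{-2}\lesssim(\bar W\bar\sigma^3)^{1/2}\lesssim1$. Indeed, if $\bar\mu\ge0$, then $(\bar W\bar\sigma^3)^{1/2}\simeq\bar y^{1/2}$. If $\bar\mu\le0$, then $(\bar W\bar\sigma^3)^{1/2}\simeq\bar y^{5/2}$ and $p\lesssim D_0+\bar y$.

Write $\mu=\cos\theta$, so that $D_0\gtrsim|\theta-\bar\theta|$ and $\int_0^\pi W\sigma^3\ft^2d\theta\lesssim N^2$. We use $|\eta_1|\le1$ where $D_0\le\kappa$, and the Cauchy--Schwarz inequality in $\bar\theta$ elsewhere. This gives
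\[
p^{3/2}|A[V_*]\eta_1|\lesssim\kappa+\int_0^\pi\frac{(\bar W\bar\sigma^3)^{1/2}\,\bar\ft}{\kappa+|\theta-\bar\theta|}\,d\bar\theta\lesssim\kappa+N\kappa^{-1/2}.
\]
The choice $\kappa=N^{2/3}$ proves \eqref{eq:sup}.

Now consider a point with $y>0$, $\vr\le2$ and $|\Phi|=hq$. It lies in $\cL$. Since $h\ll\eps$, formula \eqref{eq:Phi} forces $p^2\gtrsim\eps$, and so $hp^{1/2}\gtrsim\eps^{13/10}$. By Lemma \ref{lem:DPhi}, \eqref{eq:sup} and (B3),
\[
|D_\tau\Phi|\lesssim(1-\mu)\big(\eps^{16/15}p^{1/2}+\eps^{3/2}+\eps^{4/3}\Lambda^2\big)=o(1)(1-\mu)hp^{1/2}.
\]
On the other hand, \eqref{eq:flow} gives
\[
D_\tau(hq)\ge ch\sigma^2p^{-3/2}-C\eps h(1-\mu)\gtrsim(1-\mu)hp^{1/2}.
\]
So, within $\{\vr\le2\}$, no particle off the axis can leave the set $\{\Phi<hq\}$ or the set $\{\Phi>-hq\}$.

By Lemma \ref{lem:data}, the particles in $\{\vr\le2\}$ with $\xi<1$ start in the first set, and those with $\xi>0$ start in the second. A particle can enter the ball $\{\vr\le2\}$ only at a point outside $\cL$, because the flow is strictly outward on $\cL\cap\{\vr=2\}$. At such a point $\xi=0$ and $\Phi<0$. This proves the lemma off the axis, and on the axis it follows by continuity.
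\end{proof}

\subsection{Proof of the second main result}

\begin{proof}[Proof of Theorem \ref{thm:blowup}]
Fix $\eps_0$ small. At $\tau=0$, assumptions (B1), (B2) and the first bound in (B3) follow from Lemmas \ref{lem:data} and \ref{lem:layer}. The bounds on $N$, $b$ and $\beta$ then follow in turn from \eqref{eq:N0}, \eqref{eq:CS} and \eqref{eq:beta}; at $\tau=0$, none of these estimates uses the bound that it is meant to give.

Near a configuration satisfying (B1)--(B3), equations \eqref{eq:frame} and \eqref{eq:mod} form a system of ordinary differential equations for $(R,a)$ in the variable $t$. Its right side is continuous, because $\{\Phi=0\}$ is a null set and $\int\xi\,\rd_x(x\chi)=|B|+o(1)$. Peano's theorem gives a local $C^1$ solution.

If (B1)--(B3) hold on $[0,\tau_1]$, then they hold there in a strictly stronger form. This is the content of Lemma \ref{lem:barrier} for (B1) and of Lemma \ref{lem:wake}(iv) for (B2). For (B3) it follows from \eqref{eq:phi}, Lemma \ref{lem:N}, \eqref{eq:beta} and \eqref{eq:CS}. The supports move continuously, and on $\{\vr=2\}$ the improved forms of (B1) and (B2) both hold. So the assumptions persist beyond $\tau_1$.

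The smooth solution cannot break down at a finite value of $\tau$. Indeed, while $\tau$ is bounded, so are $t$, $R$ and $1/a$, and $r\le2R$ on $\supp w$. Hence $\|w\|_{L^\infty}\le15(2R)^nL$. The interpolation inequality
\[
\|\bv\|_{L^\infty}\lesssim\|\bv\|_{L^2}^{2/(d+2)}\|w\|_{L^\infty}^{d/(d+2)}
\]
then bounds $L$, and with it $\|w\|_{L^\infty}$. The Beale--Kato--Majda criterion \cite{BKM,KP} continues the solution.

Thus (B1)--(B3) hold for all $\tau\ge0$. Since $\dot\eps\simeq-\eps^2$, we have $\eps\to0$ and $R\to\infty$. Lemma \ref{lem:position} and (B2) show that $\xi\to\one_B$ in $L^1_{\rm loc}$. Since $\xi=1$ for $\vr<\frac34$, we have $L\ge R$ and $\|w\|_{L^\infty}\gtrsim R^na\simeq R^{4n/7}$. Finally, $dR/dt\simeq R^{n/7}$ by \eqref{eq:scales}. Integrating this relation, with $n=d-3$, gives the three cases of the theorem.
\end{proof}

\end{document}
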